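\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Width-independent acceleration of dual first order methods\\
for positive conic programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The complexity estimates of dual fast gradient methods depend on the norm of
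the constraint matrix, the curvature of the objective and the size of an
optimal multiplier. We show that for packing problems this dependence on the
data can be removed while the accelerated rate is kept. For weighted
$\alpha$-fair utility maximization, $0<\alpha\le1$, we give a dual fast
gradient method that finds a feasible point and a dual certificate of relative
accuracy $\eps\le\alpha$ in $\tO(1/\sqrt{\alpha\eps})$ matrix-vector products.
The hidden factor is polylogarithmic in the dimensions and in $1/\eps$, and
does not depend on the matrix or the weights. The case $\alpha=1$ gives the
rate $\tO(1/k^2)$ for proportional fairness, Poisson likelihood maximization
and log-optimal portfolios. For positive linear and semidefinite programs we
obtain $\tO(1/\eps)$ parallel iterations, where the earlier width-independent
bound is $\tO(1/\eps^2)$. We prove that all these estimates are optimal for
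deterministic methods, up to logarithmic factors.
\end{abstract}

\noindent\textbf{AMS Subject Classification:} 90C25; 90C05; 90C22; 68W10.

\section{Introduction}

Many conic convex programs have nonnegative data: each variable consumes
resources, and the total consumption is bounded in the order of a cone.
Examples are network utility maximization \cite{KMT,MW}, packing and covering
linear programs \cite{LN}, and packing semidefinite programs \cite{JY}. The
dual of utility maximization with logarithmic utilities is the likelihood
problem of emission tomography \cite{SV}, which is also the log-optimal
portfolio problem \cite{Cover}.

Dual first order methods suit these problems, since an iteration only exchanges
prices and loads between constraints and variables. Necoara and Patrascu
\cite{NP} analyze such methods for conic constraints with matrix $G$ and a
$\sigma_f$-strongly convex objective. For the dual fast gradient method they
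bound the error of an average primal sequence by
$\cO(L_{\rm d}R_{\rm d}^2/k^2)$. Here $L_{\rm d}=\|G\|^2/\sigma_f$, and
$R_{\rm d}$ is the norm of an optimal multiplier when the method starts at
zero. Network problems are treated in the same spirit in \cite{BNOT}. For
general data such estimates cannot be improved \cite{Nem92,OX}. However,
$R_{\rm d}$ is not known in advance, and for utility maximization the constant
$L_{\rm d}R_{\rm d}^2$ depends polynomially on the size of the network and on
the spread of the capacities and weights.

A second line of work, started by Luby and Nisan \cite{LN}, gives
\emph{width-independent} methods. Their iteration count for relative accuracy
$\eps$ depends on the data at most through logarithms. For packing and covering
linear programs the count was reduced from $\tO(\eps^{-4})$ \cite{LN,Young} to
$\tO(\eps^{-3})$ \cite{AO15} and then to $\tO(\eps^{-2})$ \cite{MRWZ}. The
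accelerated dependence $1/\eps$ was reached by sequential randomized coordinate
methods \cite{AO19,WRM}, and by parallel methods that pay a polynomial factor
in the width or the dimension \cite{Nes05,BSW}. For packing semidefinite
programs, $\tO(\eps^{-3})$ iterations were obtained in \cite{ALO,PTZ}, and
$\tO(\eps^{-2})$ follows from the Schatten norm method of \cite{JLT}.

For $\alpha$-fair utilities with fixed $\alpha\in[0,1]$, the method of
\cite{DFO} needs $\tO(\eps^{-2})$ iterations. For $\alpha=1$ and equal weights,
\cite{CMP} improves this to $\tO(\eps^{-1})$ in the normalization used below.
On the dual side, the multiplicative algorithm of \cite{Cover,SV} has error
$\cO(\log m/k)$ on the simplex in $\R^m$ \cite{Zhao}. Relative smoothness alone
cannot improve this rate, because that class of functions admits no black-box
acceleration \cite{DTAB}, even with the entropy as reference function
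\cite{AgO}.

Thus one theory has the fast rates and the other has constants free of the
data. To our knowledge, no parallel method has been shown to have both. This
paper gives such methods.

\medskip
\noindent\textit{Contributions.} Let $n$ be the number of variables and $m$ the
number of constraints, or the order of the matrices. Let
$r=\cO(\log(mn/\eps))$. A \emph{round} uses the constraint operator and its
adjoint once each.

\noindent(i) For weighted $\alpha$-fair utilities with $4\eps\le\alpha\le1$, we
find a feasible point and a dual certificate of relative accuracy $5\eps$ in
$\cO(r^6/\sqrt{\alpha\eps})$ rounds (Theorem~\ref{th:fair}). The method is a
dual fast gradient scheme in which each gradient evaluation is replaced by a
short ascending price auction.

\noindent(ii) For $\alpha=1$ this gives the rate $\tO(1/k^2)$, uniformly in the
data, for the likelihood and portfolio problems (Corollary~\ref{cor:log}).

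\noindent(iii) For packing linear and semidefinite programs and their covering
duals, we reach relative accuracy $5\eps$ in $\cO(r^4/\eps)$ rounds
(Theorem~\ref{th:sdp}).

\noindent(iv) Every deterministic method needs
$\Omega(\min\{1/\eps,1/\sqrt{\alpha\eps}\})$ rounds (Theorem~\ref{th:lower}).
Hence (i) and (iii) are optimal up to logarithmic factors.

\medskip
\noindent\textit{Notations:} We write $\one$ for the vector of ones. Products,
quotients, inequalities and scalar functions of vectors are componentwise. For
symmetric matrices, $\ip XY=\tr(XY)$, $\|X\|$ is the spectral norm, and
$\preceq$ is the semidefinite order. For positive vectors,
$\KL(a,b)=\sum_j(a_j\log(a_j/b_j)-a_j+b_j)$. Constants in $\cO$ and $\Omega$
are absolute, and $\tO$ hides logarithmic factors.

\section{Problem formulation}

For $\alpha\in[0,1]$ define
\[
\phi(t)=\frac{t^{1-\alpha}-1}{1-\alpha}\quad(\phi=\log\text{ if }\alpha=1),
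\qquad f(u)=\sum_{j=1}^n w_j\phi(u_j),\qquad M(u)=\phi^{-1}(f(u)).
\]
Our first problem is to maximize the utility $f$, or equivalently $M$:
\begin{equation}\label{eq:P}
M^*=\max_{u\ge0}\ M(u)\quad\text{s.t.}\quad Gu\le\one .
\end{equation}

\begin{assumption}\label{as}
The matrix $G\in\R^{m\times n}$ is nonnegative and has no zero column. The
weights $w_j$ are positive and sum to one.
\end{assumption}

Arbitrary positive capacities reduce to \eqref{eq:P} by scaling the rows. The
function $M$ is the weighted power mean of order $1-\alpha$. It is monotone and
positively homogeneous, and $M(u)\le\ip wu$. For $\alpha=0$, problem
\eqref{eq:P} is a packing linear program. Each multiplier $x>0$ gives the upper
bound
\[
D(x)=\max\{M(u):\ u\ge0,\ \ip x{Gu}\le\ip x\one\}\ \ge\ M^* .
\]

Our second problem has nonzero matrices $G_1,\dots,G_n\succeq0$ of order $m$ as
data. With $Gu=\sum_ju_jG_j$ and $G^*X=(\ip{G_j}X)_{j=1}^n$, it is the pair
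\begin{equation}\label{eq:SDP}
\max\{\ip\one u:\ u\ge0,\ Gu\preceq I\}
=\min\{\tr X:\ X\succeq0,\ G^*X\ge\one\}.
\end{equation}
Both sides are strictly feasible, so the two values agree and are attained.
Diagonal matrices give all packing and covering linear programs, after scaling.

\begin{definition}
An \emph{$\eps$-primal-dual solution} of \eqref{eq:P} is a feasible $u$ and a
multiplier $x>0$ with $M(u)\ge(1-\eps)D(x)$. For \eqref{eq:SDP} it is a
feasible pair $(u,X)$ with $\ip\one u\ge(1-\eps)\tr X$.
\end{definition}

We work in exact real arithmetic with elementary functions. For linear
constraints, a round of our methods has work proportional to $m$ plus the
number of nonzeros of $G$, and logarithmic depth. For \eqref{eq:SDP} a round
also evaluates a matrix exponential or logarithm. Throughout, $0<\eps\le1/4$
and
\begin{equation}\label{eq:r}
r=100+\lceil4\log(mn/\eps)\rceil,\qquad\text{so that}\qquad
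e^r\ge10^4\max\{(mn/\eps)^4,\ r^3(mn/\eps)^2\}.
\end{equation}

\subsection{Preliminary results}

We shall use the relations
\begin{equation}\label{eq:phi}
\log t\le\phi(t)\le t-1,\qquad \phi(at)=\phi(a)+a^{1-\alpha}\phi(t).
\end{equation}
For $\alpha>0$ and $x>0$, the Lagrangian subproblem of \eqref{eq:P} and its
solution are
\[
S(x)=\max_{u\ge0}\ f(u)-\ip x{Gu},\qquad u(x)=(w/G^\top x)^{1/\alpha}.
\]
Let $a=G^\top\one$. Multiplying $G$ by a positive number does not affect
relative accuracy, so we may normalize $M(\one/a)=1$. This costs one round.

\begin{lemma}\label{lem:norm}
Let Assumption \ref{as} hold, $\alpha\in(0,1]$ and $M(\one/a)=1$. Then
$\hat u^0=\one/(na)$ is feasible, and
\[
1/n\le M^*\le m,\qquad f(\hat u^0)\ge-\log n,\qquad
Gu(\one)\le\one,\qquad S(\one)\le0 .
\]
\end{lemma}

\begin{proof}
Since $G_{ij}\le a_j$, the point $\hat u^0$ is feasible. We have
$M(\hat u^0)=1/n$ and $f(\hat u^0)=\phi(1/n)\ge-\log n$. A feasible $u$
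satisfies $\ip au\le m$, hence $u\le m/a$ and $M(u)\le m$.

The normalization gives $\sum_jw_ja_j^{\alpha-1}=1$. Therefore
$a_ju_j(\one)=(w_ja_j^{\alpha-1})^{1/\alpha}\le w_ja_j^{\alpha-1}$, and
$\ip\one{Gu(\one)}\le1$. In particular $u(\one)\le\one/a$, so
$S(\one)\le f(\one/a)=0$.
\end{proof}

The next inequality takes the place of the descent lemma. Bounds of this type
are standard for positive programs, see \cite{ALO,PTZ}.

\begin{lemma}\label{lem:exp}
Let $H$ be symmetric, $G_j\succeq0$, $u\ge0$, $\sum_ju_jG_j\preceq\beta I$ and
$|h_j|\le1/\beta$. Then $W=\sum_ju_jh_jG_j$ satisfies $\|W\|\le1$ and
\[
\tr e^{H+W}\le\tr e^H+\sum_j\ip{G_j}{e^H}\,u_j\,(h_j+\beta h_j^2).
\]
\end{lemma}

\begin{proof}
We have $\pm W\preceq\beta^{-1}\sum_ju_jG_j\preceq I$, so
$e^W\preceq I+W+W^2$. The Golden--Thompson inequality
$\tr e^{H+W}\le\tr(e^He^W)$ \cite{Bhatia} then gives
$\tr e^{H+W}\le\ip{e^H}{I+W+W^2}$. Moreover,
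\[
\begin{pmatrix}\beta I&W\\ W&\sum_ju_jh_j^2G_j\end{pmatrix}
\succeq\sum_ju_j\begin{pmatrix}1&h_j\\ h_j&h_j^2\end{pmatrix}\otimes G_j
\succeq0 .
\]
Taking the Schur complement yields $W^2\preceq\beta\sum_ju_jh_j^2G_j$.
\end{proof}

\section{Rate of convergence of a dual fast gradient algorithm with auction}
\label{sec:fair}

In this section $4\eps\le\alpha\le1$ and $M(\one/a)=1$. We set
\[
q=\frac r\eps,\qquad\theta=\frac1{50r^3}\sqrt{\frac\eps\alpha},\qquad
\tau=\alpha\theta,\qquad J=2r^2 .
\]
These parameters satisfy
\begin{equation}\label{eq:par}
\tau\le\theta\le\frac1{100r^3},\qquad q\tau\theta=\frac1{2500r^5},\qquad
\frac1\tau\le\frac{25r^3}\eps .
\end{equation}
The constraints are smoothed by an exponential penalty $\Psi$, with conjugate
$\Psi^*$:
\[
\Psi(v)=\frac1q\sum_ie^{q(v_i-1)},\qquad
\Psi^*(x)=\sum_ix_i\Big(1+\frac{\log x_i-1}q\Big).
\]
We also need two scalar functions of $s>0$:
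\[
g(s)=\frac1{1+(s/(20r))^r},\qquad
h(s)=\begin{cases}-2\theta(s-1),&s\le6r^2,\\ 0,&s>6r^2.\end{cases}
\]
Note that $|h|\le12\theta r^2\le1/(8r)$. The algorithm updates a multiplier
$x^k$, an average primal point $\hat u^k$, and an upper bound $v^k$ on the load
$G\hat u^k$.

\begin{center}
\framebox{\parbox{0.92\textwidth}{
\begin{center}\textbf{Algorithm (A-DFG)}\end{center}
Start from $x^0=v^0=\one$ and $\hat u^0=\one/(na)$. For $k\ge0$:
\begin{enumerate}
\item $u^k=u(x^k)$.
\item (Auction) Put $b^0=(1-\eps)\one$. For $t=0,\dots,J$ compute
\[
y^t=\nabla\Psi(b^t),\qquad s^t=\frac{G^\top y^t}{G^\top x^k},\qquad
\ell^t=(1-\tau)v^k+\tau G\big(u^kg(s^t)\big),
\]
and, if $t<J$, put
$b^{t+1}=\max\big\{b^t,\ \min\{b^t+\tfrac1{qr}\one,\ \ell^t\}\big\}$.

Let $(b,y,s)=(b^J,y^J,s^J)$.
\item $\xi^k=u^k\,g(s)\,(\one+h(s))$.
\item $x^{k+1}=(1-\tau)x^k+\tau y$,\qquad
$\hat u^{k+1}=(1-\tau)\hat u^k+\tau\xi^k$,

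$v^{k+1}=\max\{(1-\eps)\one,\ (1-\tau)v^k+\tau G\xi^k\}$.
\end{enumerate}}}
\end{center}

If $g$ were identically one, step 2 would evaluate $\nabla\Psi$ at an
extrapolated load, up to clipping. We would then have a fast gradient scheme
with primal averaging, of the kind studied in \cite{Nes05,Nes05b,NP}. Its
analysis needs $\tau^2qs_j=\cO(\alpha)$, where $s_j$ is the ratio of the new
price of variable $j$ to its average price. These ratios can be polynomially
large, and this is the obstacle to a width-independent bound.

In the auction, prices rise gradually, and a variable withdraws its demand once
its ratio passes about $20r$. The withdrawal produces a gain in the duality
gap, which pays for both the lost utility and the large ratios. The slow
monotone growth of prices is borrowed from \cite{LN,Young}. The new point is
that a polylogarithmic number of such steps can replace the gradient inside an
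accelerated method.

The gain is measured by
\[
\lambda(s)=1-g(s),\qquad
\Gamma(s)=\int_1^{\max\{1,s\}}\lambda(\sigma e^{-1/r})\,d\sigma .
\]
Within iteration $k$ we write
\[
\ell=(1-\tau)v^k+\tau Gu^k,\qquad
c_j=(G^\top x^k)_j\,u^k_j=w_j(u_j^k)^{1-\alpha}.
\]

\begin{lemma}\label{lem:auction}
Suppose that $x^k\ge e^{-r}\one$ and $v^k\ge0$. Then the output of the auction
has the following properties:

\noindent(a) $|b_i-1|\le\eps$, $e^{-r}\le y_i\le e^r$ and $0<s_j\le e^{2r}$ for
all $i,j$;

\noindent(b) if $b_i<1+\eps$, then $\ell^J_i\le b_i$;

\noindent(c) $\ip y{\ell-b}\ge\tau\sum_jc_j\Gamma(s_j)-2me^{-r}$.
\end{lemma}

\begin{proof}
The sequences $b^t,y^t,s^t$ are nondecreasing, so $\ell^t$ is nonincreasing.
Each step raises $b_i^t$ by at most $1/(qr)$, and $J/(qr)=2\eps$. This proves
(a). It also gives $s^{t+1}\le e^{1/r}s^t$. Since $y^0=e^{-r}\one\le x^k$, we
have $s^0\le\one$.

If $b_i<1+\eps$, some step $t$ raised $b_i^t$ by less than $1/(qr)$. Then
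$b_i\ge b_i^{t+1}\ge\ell^t_i\ge\ell_i^J$, which is (b).

For (c), suppose that $y_i^{t+1}>y_i^t$. Let $t'\ge t$ be the last step at
which component $i$ is raised. Then
$b_i=b_i^{t'+1}\le\ell_i^{t'}\le\ell_i^t$. Hence, for every $t<J$,
\[
\ip{y^{t+1}-y^t}{\ell-b}\ge\ip{y^{t+1}-y^t}{\ell-\ell^t}
=\tau\sum_jc_j\lambda(s_j^t)(s_j^{t+1}-s_j^t).
\]
For $\sigma\in[s_j^t,s_j^{t+1}]$ we have
$\lambda(s_j^t)\ge\lambda(\sigma e^{-1/r})$. Summing over $t$ and using
$s_j^0\le1$, we get $\ip{y-y^0}{\ell-b}\ge\tau\sum_jc_j\Gamma(s_j)$. Finally,
$\ip{y^0}{\ell-b}\ge-2me^{-r}$.
\end{proof}

By step 4, $u^{k+1}=u^kz(s)$, where we define
\[
z(s)=(1+\tau(s-1))^{-1/\alpha},\qquad
\Delta(s)=\int_1^s(1-z(\sigma))\,d\sigma .
\]
The analysis reduces to two scalar inequalities.

\begin{lemma}\label{lem:scalar}
Let $0<s\le e^{2r}$, $g=g(s)$ and $h=h(s)$. Then
\begin{align}
\Delta(s)-\phi\big(g(1+h)\big)+sgh+6q\tau sh^2-\Gamma(s)&\le2e^{-r},
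\label{eq:sc1}\\
z(s)&\le1-\theta+4\theta g(1+h).\label{eq:sc2}
\end{align}
\end{lemma}

\begin{proof}
Convexity of $z$ and Bernoulli's inequality give, respectively,
\begin{equation}\label{eq:z}
z(\sigma)\ge1-\theta(\sigma-1)\quad(\sigma\ge1),\qquad
z(\sigma)\le\frac1{1-\theta(1-\sigma)}\le1+2\theta(1-\sigma)
\quad(0\le\sigma\le1).
\end{equation}
Thus $\Delta(s)\le\theta(s-1)^2$. We prove \eqref{eq:sc1} in two cases.

\smallskip
\noindent\textbf{Case 1}: $s\le6r^2$. By \eqref{eq:phi},
$-\phi(g(1+h))\le-\log g-h+h^2$. Also $sgh\le sh+s\lambda(s)/(8r)$. So the left
side of \eqref{eq:sc1} is at most
\[
\Big[\theta(s-1)^2+(s-1)h+(1+6q\tau s)h^2\Big]+\Big[C(s)-\Gamma(s)\Big],
\qquad C(s)=-\log g(s)+\frac{s\lambda(s)}{8r}.
\]
The first bracket equals $\theta(s-1)^2(-1+4\theta+24q\tau\theta s)$, which is
nonpositive by \eqref{eq:par}.

For $s\le20r/e$, both $-\log g(s)$ and $\lambda(s)$ are at most $e^{-r}$, so
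$C(s)\le2e^{-r}$. For $s\ge20r/e$ we use $(-\log g)'=r\lambda/s$ and
$(s\lambda)'\le(r+1)\lambda$ to get
\[
C'(s)\le\Big(\frac e{20}+\frac{r+1}{8r}\Big)\lambda(s)\le\frac{\lambda(s)}e
\le\lambda(se^{-1/r})=\Gamma'(s).
\]
Since $\Gamma\ge0$, the second bracket is at most $2e^{-r}$.

\smallskip
\noindent\textbf{Case 2}: $s>6r^2$. Now $h=0$, and $-\phi(g)\le-\log g\le2r^2$
because $s\le e^{2r}$. By \eqref{eq:z}, $z\ge1/2$ on $[1,6r^2]$, so
$\Delta(s)\le s-1-(6r^2-1)/2$. Further,
\[
\int_0^\infty g(\sigma e^{-1/r})\,d\sigma
\le20re^{1/r}\Big(1+\frac1{r-1}\Big)\le21r,
\]
so $\Gamma(s)\ge s-1-21r$. The left side of \eqref{eq:sc1} is therefore at most
$-r^2+21r+1/2<0$.

\smallskip
It remains to prove \eqref{eq:sc2}. If $s\ge3$, then
$z(s)\le(1+2\tau)^{-1/\alpha}\le(1+2\theta)^{-1}\le1-\theta$. If $s<3$, then
$g(1+h)\ge3/4$, while $z(s)\le z(0)\le1+2\theta$.
\end{proof}

\subsection{Convergence in the average primal sequence}

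We measure progress by the smoothed duality gap
\[
\cE_k=\Psi(v^k)-f(\hat u^k)+S(x^k)+\Psi^*(x^k).
\]

\begin{lemma}\label{lem:main}
Under Assumption \ref{as}, the iterates of Algorithm \textbf{(A-DFG)} satisfy,
for all $k\ge0$,
\begin{align}
&x^k\ge e^{-r}\one,\qquad G\hat u^k\le v^k,\qquad
(1-\eps)\one\le v^k\le(1+\eps)\one,\label{eq:I1}\\
&Gu^k\le5\cdot\one+\frac4\alpha(v^k-\one),\label{eq:I2}\\
&\cE_k\le(1-\tau)^k(m+\log n)+3me^{-r}/\tau.\label{eq:I3}
\end{align}
\end{lemma}

\begin{proof}
For $k=0$ the claims follow from Lemma~\ref{lem:norm} and
$\Psi(\one)+\Psi^*(\one)=m$. Assume that they hold for $k$. Since
$\eps\le\alpha/4$, we have $Gu^k\le6\cdot\one$. Therefore
$\sum_jc_j=M(u^k)^{1-\alpha}\le6m$. Write $g_j=g(s_j)$, $h_j=h(s_j)$ and
\[
\tilde v=b+\tau G\big(u^kg(s)h(s)\big).
\]
We first bound the new gap with $\tilde v$ in place of $v^{k+1}$.

\smallskip
\noindent\textit{Step 1: contraction.} By \eqref{eq:par},
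$6q\tau|h_j|\le72r^2q\tau\theta\le1$. Apply Lemma~\ref{lem:exp} to the diagonal
matrices formed by the columns of $G$, with
$H=\operatorname{diag}(q(b-\one))$, the vector $q\tau u^k$, the coefficients
$g_jh_j$, and $\beta=6q\tau$. We obtain $|\tilde v_i-b_i|\le1/q$ and
\begin{equation}\label{eq:a1}
\Psi(\tilde v)\le\Psi(b)+\tau\sum_jc_js_j\big(g_jh_j+6q\tau h_j^2\big).
\end{equation}
Since $y=\nabla\Psi(b)$, we have
$\Psi(b)=\ip y\ell-\Psi^*(y)-\ip y{\ell-b}$. Lemma~\ref{lem:auction}(c) and
Fenchel's inequality $\ip y{v^k}-\Psi^*(y)\le\Psi(v^k)$ give
\begin{equation}\label{eq:a2}
\Psi(b)\le(1-\tau)\Psi(v^k)+\tau\big(\ip y{Gu^k}-\Psi^*(y)\big)
-\tau\sum_jc_j\Gamma(s_j)+2me^{-r}.
\end{equation}
The function $S$ is separable in the prices $(G^\top x)_j$, with partial
derivatives $-u_j(x)$. Hence
$S(x^{k+1})=S(x^k)-\tau\sum_jc_j\int_1^{s_j}z(\sigma)\,d\sigma$. Using
$S(x^k)=f(u^k)-\sum_jc_j$ and $\sum_jc_js_j=\ip y{Gu^k}$, we rewrite this as
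\begin{equation}\label{eq:a3}
S(x^{k+1})=(1-\tau)S(x^k)+\tau\big(f(u^k)-\ip y{Gu^k}\big)
+\tau\sum_jc_j\Delta(s_j).
\end{equation}
Convexity of $\Psi^*$ and of $-f$, together with \eqref{eq:phi}, gives
\begin{align}
\Psi^*(x^{k+1})&\le(1-\tau)\Psi^*(x^k)+\tau\Psi^*(y),\label{eq:a4}\\
-f(\hat u^{k+1})&\le-(1-\tau)f(\hat u^k)-\tau f(u^k)
-\tau\sum_jc_j\phi\big(g_j(1+h_j)\big).\label{eq:a5}
\end{align}
Add \eqref{eq:a1}--\eqref{eq:a5}. The terms $\ip y{Gu^k}$, $\Psi^*(y)$ and
$f(u^k)$ cancel, and the coefficient of $\tau c_j$ is the left side of
\eqref{eq:sc1}. Thus
\begin{equation}\label{eq:a6}
\tilde\cE:=\Psi(\tilde v)-f(\hat u^{k+1})+S(x^{k+1})+\Psi^*(x^{k+1})
\le(1-\tau)\cE_k+(2+12\tau)me^{-r}.
\end{equation}

\smallskip
\noindent\textit{Step 2: no price reaches its ceiling.} By \eqref{eq:r} and
\eqref{eq:par},
\begin{equation}\label{eq:tiny}
3me^{-r}/\tau\le\eps/(2n).
\end{equation}
So \eqref{eq:I3} and \eqref{eq:a6} give $\tilde\cE\le m+\log n+1$. Next,
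$G\xi^k\le7\cdot\one$, hence $G\hat u^{k+1}\le2\cdot\one$ and
$f(\hat u^{k+1})\le\phi(2m)\le2m$. Also, for every $x>0$,
\[
S(x)+\Psi^*(x)\ge f(\hat u^0)-\ip x{G\hat u^0}+\Psi^*(x)
\ge f(\hat u^0)-\Psi(G\hat u^0)\ge-\log n-m .
\]
Combining these bounds, $\Psi(\tilde v)\le4m+2\log n+1\le7mn$. Therefore
$e^{q(\tilde v_i-1)}\le7mnq<e^{r-1}$, that is, $\tilde v_i<1+\eps-1/q$. It
follows that $b_i<1+\eps$ for all $i$. Lemma~\ref{lem:auction}(b) now gives
\[
(1-\tau)v^k+\tau G\xi^k=\ell^J+\tau G\big(u^kg(s)h(s)\big)\le\tilde v .
\]
Consequently $v^{k+1}\le\max\{(1-\eps)\one,\tilde v\}\le(1+\eps)\one$, and
$\Psi(v^{k+1})\le\Psi(\tilde v)+me^{-r}/q$. With \eqref{eq:a6} we get
$\cE_{k+1}\le(1-\tau)\cE_k+3me^{-r}$, which proves \eqref{eq:I3} for $k+1$. The
other parts of \eqref{eq:I1} follow from step 4 of the algorithm and
$y\ge e^{-r}\one$.

\smallskip
\noindent\textit{Step 3: the load of the last iterate.} By \eqref{eq:sc2},
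$u^{k+1}\le(1-\theta)u^k+4\theta\xi^k$. By the definition of $v^{k+1}$,
\[
\theta G\xi^k\le\frac1\alpha(v^{k+1}-v^k)+\theta v^k .
\]
Using \eqref{eq:I2} for $k$, we obtain
\[
(Gu^{k+1})_i\le5+\frac4\alpha(v_i^{k+1}-1)
+\theta\Big[-1+4\Big(\frac1\alpha-1\Big)(1-v_i^k)\Big].
\]
The bracket is nonpositive, since $1-v_i^k\le\eps\le\alpha/4$. This proves
\eqref{eq:I2} for $k+1$.
\end{proof}

\begin{theorem}\label{th:fair}
Let Assumption \ref{as} hold and $4\eps\le\alpha\le1$. After
$k=\lceil r/\tau\rceil$ iterations of Algorithm \textbf{(A-DFG)}, the pair
$(\hat u^k/(1+\eps),\,x^k)$ is a $5\eps$-primal-dual solution of \eqref{eq:P}.
The total number of rounds is
\[
\cO\Big(\frac{\log^6(mn/\eps)}{\sqrt{\alpha\eps}}\Big).
\]
\end{theorem}

\begin{proof}
Feasibility follows from \eqref{eq:I1}. By \eqref{eq:I3}, \eqref{eq:tiny} and
\eqref{eq:r}, we have $\cE_k\le\eps/n$. Since $x^k\ge e^{-r}\one$, we also have
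$\Psi^*(x^k)\ge(1-2\eps)\ip{x^k}\one$.

Let $u'$ attain $D(x^k)$. Testing the maximum that defines $S(x^k)$ at
$(1-2\eps)u'$ gives
\[
S(x^k)+\Psi^*(x^k)\ge\phi(d),\qquad\text{where}\quad
d=(1-2\eps)D(x^k)\ge\frac1{2n}.
\]
As $\Psi\ge0$, it follows that $f(\hat u^k)\ge\phi(d)-\eps/n$. By concavity,
\[
\phi((1-2\eps)d)\le\phi(d)-2\eps d^{1-\alpha}\le\phi(d)-\eps/n .
\]
Hence $M(\hat u^k)\ge(1-2\eps)^2D(x^k)$, and division by $1+\eps$ gives the
stated accuracy. Each iteration takes $\cO(r^2)$ rounds, and
$r/\tau=50r^4/\sqrt{\alpha\eps}$.
\end{proof}

For fixed $\alpha$, this is the order $1/\sqrt\eps$ of the average primal
sequence in \cite{NP}, with a polylogarithm in place of
$L_{\rm d}R_{\rm d}^2$. The output is exactly feasible, and the number of
rounds is known before $G$ and $w$ are.

\subsection{Logarithmic utilities}

For $\alpha=1$, the dual of \eqref{eq:P} is the problem
\begin{equation}\label{eq:ML}
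\mathcal L^*=\max\Big\{\mathcal L(x)=\sum_jw_j\log(G^\top x)_j:\quad
x\ge0,\ \ip\one x=1\Big\}.
\end{equation}
It covers Poisson likelihood maximization, the estimation of mixture weights,
and the log-optimal portfolio problem.

\begin{corollary}\label{cor:log}
Let Assumption \ref{as} hold, $\alpha=1$ and $\eps\le1/10$, and let $u^*$ solve
\eqref{eq:P}. In $\cO(\eps^{-1/2}\log^6(mn/\eps))$ rounds we obtain points
$\bar u$ and $\bar x$, feasible for \eqref{eq:P} and \eqref{eq:ML}, such that
\[
\mathcal L^*-\mathcal L(\bar x)\le10\eps,\qquad
\sum_jw_j\Big(\frac{\bar u_j}{u_j^*}-1-\log\frac{\bar u_j}{u_j^*}\Big)
\le f(u^*)-f(\bar u)\le10\eps .
\]
\end{corollary}

\begin{proof}
Take $\bar u=\hat u^k/(1+\eps)$ and $\bar x=x^k/\ip\one{x^k}$. For positive $x$
in the simplex, $\log D(x)=\sum_jw_j\log w_j-\mathcal L(x)$. Moreover,
\[
D(x)\ge M^*\ge M(\bar u)\ge(1-5\eps)D(\bar x).
\]
So both objective errors are at most $-\log(1-5\eps)\le10\eps$. The optimality
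condition $\sum_jw_j(\bar u_j/u_j^*-1)\le0$ gives the remaining inequality.
\end{proof}

This does not conflict with \cite{DTAB,AgO}, since the auction uses products
with $G$ that are not gradients of $\mathcal L$.

\section{Rate of convergence for linear objectives and semidefinite constraints}

The auction relies on componentwise monotonicity, so \eqref{eq:SDP} needs a
different method. We apply the Bregman proximal point method \cite{Eck,Nem04} to
the Lagrangian, with unit step and with the entropy on both sides. Its
$\tO(1/k)$ rate does not involve the width. The point is that each proximal
step can be computed to high accuracy in $\cO(r^3)$ rounds. For this we use the
gradient truncation of \cite{AO15,ALO}, and show that it converges linearly on
the proximal subproblem.

Scale the data so that $\min_j\tr G_j=1$. Discard the variables with
$\tr G_j>m/\eps$, setting them to zero, and let $n$ count the remaining ones.
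The optimal value $F^*$ of the remaining problem lies in $[1,m]$, since a
coordinate vector is primal feasible and $I$ is dual feasible. In this section
\[
\delta=e^{-r},\qquad\eta=\frac1{1100r^2},\qquad J=\frac{20r}\eta .
\]

\begin{center}
\framebox{\parbox{0.92\textwidth}{
\begin{center}\textbf{Algorithm (EPM)}\end{center}
Start from $u^0=\one/n$ and $X^0=I/m$. For $k\ge0$:
\begin{enumerate}
\item Define $X(z)=\exp(\log X^k+Gz-I)$ and
$\Phi(z)=\tr X(z)+\KL(z,eu^k)$.
\item Put $z^0=\delta\one$. For $t=0,\dots,J-1$ compute
\[
z^{t+1}=z^t\exp\big(-\eta\min\{\nabla\Phi(z^t),\one\}\big).
\]
\item $u^{k+1}=z^J+\delta\one$,\qquad $X^{k+1}=X(z^J)+\delta I$.
\end{enumerate}}}
\end{center}

Here $\nabla\Phi(z)=G^*X(z)+\log(z/(eu^k))$. The function $\Phi$ is strictly
convex and has a positive minimizer $\hat z^k$. With $\hat X^k=X(\hat z^k)$,
\begin{equation}\label{eq:prox}
\log\hat z^k=\log u^k+\one-G^*\hat X^k,\qquad
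\log\hat X^k=\log X^k+G\hat z^k-I .
\end{equation}
By construction $u^k\ge\delta\one$ and $X^k\succeq\delta I$. We denote
$\mu_k=\ip\one{u^k}+\tr X^k$.

\begin{lemma}\label{lem:inner}
If $\mu_k\le16m^2n$, then
\begin{equation}\label{eq:sand}
\hat z^k\le u^{k+1}\le\hat z^k+2\delta\one,\qquad
\hat X^k\preceq X^{k+1}\preceq\hat X^k+2\delta I .
\end{equation}
\end{lemma}

\begin{proof}
Since $\|Gz^0\|\le\delta mn/\eps\le1$ and $z^0\le eu^k$, we have
$\Phi(z^0)\le e\mu_k\le44m^2n\le e^r$. Consider a step from $z=z^t$ to
$z^+=z^{t+1}$, and assume inductively that $\Phi(z)\le\Phi(z^0)$. Then
$X(z)\preceq e^rI$. As $\log X^k\succeq-rI$, this implies $Gz\preceq3rI$. Write
\[
p=G^*X(z),\quad\gamma=\nabla\Phi(z),\quad d=\min\{\gamma,\one\},\quad
h=e^{-\eta d}-\one,\quad Q=\sum_jz_j\gamma_jd_j .
\]
Each step lowers $\log z_j$ by at most $\eta$, so
$\log(z_j/(eu_j^k))\ge-22r$. Therefore $|d_j|\le22r$ and
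$p_j\le\gamma_j+22r$. Treating $\gamma_j\le1$ and $\gamma_j>1$ separately, we
find
\begin{equation}\label{eq:d}
d_j^2\le\gamma_jd_j,\qquad p_jd_j^2\le(22r+1)\gamma_jd_j,\qquad
0\le\gamma_j-d_j\le\gamma_jd_j .
\end{equation}
Moreover, $h_j$ has the sign of $-d_j$, and
$\frac34\eta|d_j|\le|h_j|\le2\eta|d_j|\le1/(25r)$. Lemma~\ref{lem:exp} with
$\beta=3r$, and the bound $\KL(z^+,z)\le\sum_jz_jh_j^2$, give
\begin{align}
\Phi(z^+)-\Phi(z)&\le\sum_jz_j\big(\gamma_jh_j+(3rp_j+1)h_j^2\big)\nonumber\\
&\le\Big(-\frac34\eta+4\eta^2(66r^2+3r+1)\Big)Q\le-\frac\eta2Q.
\label{eq:desc}
\end{align}
In particular the induction continues.

Let $K(z)=\KL(\hat z^k,z)$ and $\Phi^*=\Phi(\hat z^k)$. Convexity of
$\tr X(\cdot)$ yields $\ip\gamma{\hat z^k-z}\le\Phi^*-\Phi(z)-K(z)$. By
\eqref{eq:d}, $\ip{\gamma-d}{z-\hat z^k}\le Q$. Since
$h_j\le-\eta d_j+\eta^2d_j^2$,
\[
K(z^+)-K(z)\le\eta\ip d{\hat z^k-z}+\eta^2Q
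\le-\eta\big(\Phi(z)-\Phi^*+K(z)\big)+2\eta Q .
\]
Together with \eqref{eq:desc}, this shows that $V=K+4(\Phi-\Phi^*)$ satisfies
$V(z^+)\le(1-\eta/4)V(z)$.

By \eqref{eq:prox}, $\hat z^k\le eu^k$. Hence
$V(z^0)\le(2r+5)\,44m^2n\le e^r$, and $K(z^J)\le e^{r-\eta J/4}=e^{-4r}$. The
scalar inequality $(\sqrt a-\sqrt b)^2\le\KL(a,b)$ now gives
\[
|z_j^J-\hat z_j^k|\le15mne^{-2r}\le\delta,\qquad
\|G(z^J-\hat z^k)\|\le15m^2n^2e^{-2r}/\eps\le1 .
\]
For symmetric $H$ and $W$, the Dyson series gives
$\|e^{H+W}-e^H\|\le\|e^H\|(e^{\|W\|}-1)$. As
$\|\hat X^k\|\le\Phi^*\le44m^2n$, we obtain
\[
\|X(z^J)-\hat X^k\|\le1320\,m^4n^3e^{-2r}/\eps\le\delta .
\]
Step 3 of the algorithm then implies \eqref{eq:sand}.
\end{proof}

\begin{theorem}\label{th:sdp}
Let $N=\lceil r/\eps\rceil$, and let $\bar u,\bar X$ be the averages of the
iterates $u^k,X^k$ of Algorithm \textbf{(EPM)} over $k=1,\dots,N$. Then
\[
u=\frac{\bar u}{1+2\eps},\qquad X=\frac{\bar X}{1-\eps}+\frac\eps mI
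\]
is a $5\eps$-primal-dual solution of \eqref{eq:SDP}. The total number of rounds
is $\cO(\eps^{-1}\log^4(mn/\eps))$.
\end{theorem}

\begin{proof}
Let $\hat\mu_k=\ip\one{\hat z^k}+\tr\hat X^k$. We add $\KL(\hat z^k,u^k)\ge0$
to Klein's inequality
$\ip{\hat X^k}{\log\hat X^k-\log X^k}-\tr\hat X^k+\tr X^k\ge0$. By
\eqref{eq:prox} the bilinear terms cancel, and
\begin{equation}\label{eq:mu}
\hat\mu_k\le\mu_k+\ip\one{\hat z^k}-\tr\hat X^k .
\end{equation}
For an optimal pair $(u^*,X^*)$ define
\[
E(u,X)=\ip\one u+\tr X-\ip{u^*}{\log u}-\ip{X^*}{\log X}.
\]
Relations \eqref{eq:prox} and the feasibility of $(u^*,X^*)$ give
\[
\ip{u^*}{\log\hat z^k-\log u^k}\ge F^*-\tr\hat X^k,\qquad
\ip{X^*}{\log\hat X^k-\log X^k}\ge\ip\one{\hat z^k}-F^* .
\]
With \eqref{eq:mu}, these imply $E(\hat z^k,\hat X^k)\le E(u^k,X^k)$.

We claim that $\mu_k\le16m^2n$ for all $k\le N$. This holds for $k=0$, since
$\mu_0=2$. Suppose it holds for all indices below $k$. By \eqref{eq:sand} and
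the operator monotonicity of the logarithm \cite{Bhatia}, each of those
iterations increases $E$ by at most $2\delta(m+n)$. Since
$2\delta(m+n)N\le1$,
\[
E(u^k,X^k)\le E(u^0,X^0)+1=3+F^*\log(mn)\le4m^2n .
\]
If $\mu_k\ge1$, we also have
$E(u^k,X^k)\ge\mu_k-2F^*\log\mu_k\ge\mu_k-2m\sqrt{\mu_k}$. These two bounds
prove the claim. Thus \eqref{eq:sand} holds for all $k<N$.

Now sum \eqref{eq:prox} over $k<N$, using $\log\hat z^k\le\log u^{k+1}$ and
$\log\hat X^k\preceq\log X^{k+1}$:
\[
\sum_{k<N}(\one-G^*\hat X^k)\le\log(nu^N)\le r\one,\qquad
\sum_{k<N}(G\hat z^k-I)\preceq\log(mX^N)\preceq rI .
\]
Summing \eqref{eq:mu}, with $\mu_{k+1}\le\hat\mu_k+2\delta(m+n)$, gives
$\sum_{k<N}(\tr\hat X^k-\ip\one{\hat z^k})\le3$. By \eqref{eq:sand} and
$2\delta mn/\eps\le\eps$, we conclude that
\[
G^*\bar X\ge(1-\eps)\one,\qquad G\bar u\preceq(1+2\eps)I,\qquad
\tr\bar X-\ip\one{\bar u}\le\frac3N+2\delta m\le\eps .
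\]
So $u$ and $X$ are feasible, where the term $(\eps/m)I$ covers the constraints
of the discarded variables. Finally, $T=\tr\bar X/(1-\eps)\ge F^*\ge1$. Hence
$\tr X\le(1+\eps)T$ and $\ip\one{\bar u}\ge(1-2\eps)T$, which gives
$\ip\one u\ge(1-5\eps)\tr X$. The number of rounds is $\cO(NJ)=\cO(r^4/\eps)$.
\end{proof}

For diagonal data all iterates are diagonal. Packing and covering linear
programs with $\nu$ nonzeros are thus solved deterministically with work
$\tO(\nu/\eps)$ and depth $\tO(1/\eps)$. Up to logarithms, this is the work
bound of the sequential randomized methods in \cite{AO19,WRM}.

\section{Lower complexity bounds}

We now consider an arbitrary deterministic method that knows $m,n,w$ and
$\alpha$. In each round it chooses real vectors $(u,x)$ and receives
$(Gu,G^\top x)$. No restriction is placed on its other computations. The proof
is a resisting oracle argument as in \cite{Nem92,OX}, modified so that the
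matrix stays nonnegative.

\begin{theorem}\label{th:lower}
Let $\alpha\in[0,1]$ and $k\ge1$. There are $m,n\le4(k+1)^2$ and weights $w$
with the following property. For every deterministic method using fewer than $k$
rounds, there is a matrix $G$ satisfying Assumption \ref{as} for which the
output $u$ is infeasible or has $M(u)\le1$, while
\[
M^*\ge1+\min\Big\{\frac1{32k},\ \frac1{128\alpha k^2}\Big\}.
\]
Here $1/0=\infty$. Consequently, relative accuracy $\eps$ requires
$\Omega(\min\{1/\eps,1/\sqrt{\alpha\eps}\})$ rounds as $\eps\to0$.
\end{theorem}

\begin{proof}
Let $B=4(k+1)$. The variables form blocks $0,\dots,k$ and the constraints form
blocks $1,\dots,k$, all of size $B$. We shall choose vectors
$\sigma_0,\dots,\sigma_k$ and $\rho_1,\dots,\rho_k$ in $[-1,1]^B$, all
orthogonal to $\one$. The nonzero blocks of $G$ are
\[
G_{t,t-1}=\frac{\one\one^\top+\rho_t\sigma_{t-1}^\top}{2B},\qquad
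G_{t,t}=\frac{\one\one^\top-\rho_t\sigma_t^\top}{2B},\qquad t=1,\dots,k .
\]
They are nonnegative and have column sums $1/2$.

Fix $\sigma_0\in\{-1,1\}^B$ with zero sum. Let $\omega_0=\omega_k=1/(2k)$, and
let $\omega_t=1/k$ otherwise. The weights are $\omega_0(\one+\sigma_0/2)/B$ on
block $0$ and $\omega_t\one/B$ on block $t\ge1$. For $u$ with blocks $u_{[t]}$,
put $\pi_t=\ip\one{u_{[t]}}/B$ and $\zeta_t=\ip{\sigma_t}{u_{[t]}}/B$. Then
\begin{equation}\label{eq:blk}
(Gu)_{[t]}=\frac{\pi_{t-1}+\pi_t}2\,\one+\frac{\zeta_{t-1}-\zeta_t}2\,\rho_t,
\qquad\ip wu=\sum_{t=0}^k\omega_t\pi_t+\frac{\zeta_0}{4k}.
\end{equation}

We may assume that there are $k-1$ queries $(u^t,x^t)$. Regard the output as
$u^k$, and put $x^k=0$. On receiving the $t$th pair, choose $\sigma_t$ as a
vertex of
\[
\{\sigma\in[-1,1]^B:\ \sigma\perp\one,\ u^1_{[t]},\dots,u^t_{[t]}\}.
\]
Choose $\rho_t$ in the same way from $x^1_{[t]},\dots,x^t_{[t]}$. Every
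$\sigma_i$ and $\rho_i$ with $i\ge t$ is then orthogonal to the corresponding
block of query $t$. Hence $Gu^t$ and $G^\top x^t$ depend only on vectors of
index at most $t$. Each query can therefore be answered consistently with the
final matrix.

Each chosen vertex has at most $k+1=B/4$ entries different from $\pm1$. Thus
$\|\sigma_t\|^2\ge3B/4$. Since $\rho_t$ has zero sum, it has both an entry $1$
and an entry $-1$.

Suppose the output $u$ is feasible. Then \eqref{eq:blk} gives
$\pi_{t-1}+\pi_t+|\zeta_{t-1}-\zeta_t|\le2$ for all $t$. By construction
$\zeta_k=0$. Averaging over $t$, we get
$\sum_t\omega_t\pi_t+|\zeta_0|/(2k)\le1$. So $M(u)\le\ip wu\le1$.

On the other hand, let $\gamma=\min\{1/4,1/(16\alpha k)\}$ and define $u$ by
$u_{[t]}=\one+\gamma B\sigma_t/\|\sigma_t\|^2$. Then $\pi_t=1$ and
$\zeta_t=\gamma$ for all $t$, so $Gu=\one$. Also $|u_j-1|\le4\gamma/3\le1/3$.
On $[2/3,4/3]$ we have $\phi(s)\ge s-1-\frac98\alpha(s-1)^2$. Using
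\eqref{eq:phi} and \eqref{eq:blk}, we conclude that
\[
M^*-1\ge f(u)\ge\frac\gamma{4k}-2\alpha\gamma^2\ge\frac\gamma{8k}.\qedhere
\]
\end{proof}

With $\alpha=0$ and diagonal matrices, the same bound applies to
\eqref{eq:SDP}. The hard instances have size polynomial in $1/\eps$, so on them
the upper and lower bounds differ only by powers of $\log(1/\eps)$.
Table~\ref{tab} collects the estimates.

\begin{table}[ht]
\centering
\caption{Width-independent numbers of rounds for relative accuracy $\eps$.
Logarithmic factors are omitted from the upper bounds.}\label{tab}
\medskip
\begin{tabular}{|l||c|c|c|}
\hline
Problem & Earlier work & This paper & Lower bound\\
\hline
\eqref{eq:P} with $\alpha=1$ & $\eps^{-1}$ \cite{CMP,Zhao}
 & $\eps^{-1/2}$ & $\eps^{-1/2}$\\
\eqref{eq:P} with $4\eps\le\alpha<1$ & $\eps^{-2}$, fixed $\alpha$ \cite{DFO}
 & $(\alpha\eps)^{-1/2}$ & $(\alpha\eps)^{-1/2}$\\
packing and covering LP & $\eps^{-2}$ \cite{MRWZ} & $\eps^{-1}$ & $\eps^{-1}$\\
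semidefinite pair \eqref{eq:SDP} & $\eps^{-2}$ \cite{JLT}
 & $\eps^{-1}$ & $\eps^{-1}$\\
\hline
\end{tabular}
\end{table}

These are complexity results: the constants and the powers of the logarithm have
not been optimized, and no numerical tests are reported. In the semidefinite
case we count rounds with exact matrix functions, and make no claim of nearly
linear work. The analysis does not cover $\alpha>1$, mixed packing and covering
constraints, or the rate $\eps^{-1/2}$ for logarithmic utilities under a
semidefinite constraint.

\end{document}
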